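# Rank rigidity for piecewise Euclidean CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group Γ act properly and cocompactly by cellular isometries on a geodesically complete, piecewise Euclidean CAT(0) complex $X$ of any dimension. We prove that Γ contains a rank one isometry unless $X$ is a metric product or a Euclidean building. We also prove that Γ satisfies the duality condition of Chen and Eberlein, and that Γ is virtually abelian or contains a non-abelian free group.

## 1. Introduction

A complete geodesic in a CAT(0) space has *rank one* if it bounds no flat half-plane. An isometry has rank one if it translates such a geodesic. The Rank Rigidity Conjecture says that a group acting properly and cocompactly on a proper, geodesically complete CAT(0) space contains a rank one isometry, unless the space is a product, a higher rank symmetric space or a Euclidean building.

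Ballmann and Buyalo [BBu] split this into two conjectures. The *Closing Lemma* says that if there is a rank one geodesic, then there is a periodic one. *Diameter Rigidity* says that if there is none, then the space is on the above list.

The main known cases are:

- Hadamard manifolds (Ballmann [Ba1], Burns–Spatzier [BS]);
- piecewise smooth complexes of dimension 2 and piecewise Euclidean complexes of dimension 3 (Ballmann–Brin [BB1, BB2]);
- cube complexes (Caprace–Sageev [CS]), and Coxeter groups and buildings (Caprace–Fujiwara [CF]);
- spaces without 3-flats (Stadler [St3], building on Ricks [Ri]);
- spaces in which every geodesic lies in an $n$-flat, $n\ge2$, and some periodic $n$-flat bounds no flat half-space (Stadler [St1, St2]).

We settle the piecewise Euclidean case in all dimensions. Our hypothesis is:

**(H)** $X$ is a locally finite, geodesically complete, piecewise Euclidean CAT(0) complex, not a point, and Γ acts on $X$ properly discontinuously and cocompactly by cellular isometries.

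Nothing is assumed about the shapes of the cells or about periodic flats. Maximal cells may have different dimensions.

**Theorem A.** *Under* (H), *either Γ contains a rank one isometry, or $X$ is a non-trivial metric product, or $X$ is a Euclidean building of dimension at least 2.*

Points $\xi,\eta\in\partial X$ are *dual* if $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\eta$ for some $\gamma_n\in\Gamma$ and $o\in X$. The *duality condition* says that the two ends of every geodesic are dual. Whether it holds for all proper cocompact actions on geodesically complete spaces is a problem of Ballmann; see [OR, §1].

**Theorem B.** *Under* (H), *Γ satisfies the duality condition.*

**Corollary C.** *Under* (H), *Γ is virtually abelian or contains a non-abelian free group.*

In particular, the Closing Lemma and Diameter Rigidity hold under (H). The proofs use the polyhedral structure, and we make no claim about general CAT(0) spaces.

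As in [Ri, St3], we distinguish whether Γ acts minimally on $\partial X$. A closed invariant subset of $\partial X$ defines a quantity that is monotone along geodesics. In §4 we prove that it is constant along *all* geodesics. This uses two flux identities. The first is a form of the invariance of the Liouville measure of [BB1]. The second detects singular geodesics, which that measure does not see, through a counting inequality in the spirit of the de Bruijn–Erdős theorem. In §5 the conserved quantity yields a splitting. In §6 we treat minimal actions, by showing that certain walls in a generic flat must be parallel or perpendicular.

## 2. Preliminaries

We use standard facts on CAT(0) spaces [BH] and buildings [KL]. Geodesics have constant speed. The parallel set of a flat $F$ is $P(F)=F\times Y$.

A *polyhedral space* is a locally finite complex of convex Euclidean polyhedra that is proper, CAT(0) and geodesically complete. A *polyhedral cone* is such a space of the form $C(L)$, the Euclidean cone over a finite spherical complex. Direct factors of polyhedral spaces are polyhedral, since a slice meets each cell in an affine section.

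We give $L$ its length metric, which is infinite between components. Points at distance $\ge\pi$ are *antipodes*. In a cone we write $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. We use the following facts freely.

**(P1)** A small ball about $x$ is isometric to a ball about the apex of the tangent cone $T_x$. We call such balls *conical* and identify them. If $x$ lies in the open cell $E$, then $T_x=V_E\times C(L_E)$, where $V_E$ is the tangent space of $E$ and $L_E$ is its link.

**(P2)** In $V\times C(L)$ with $V$ Euclidean, a geodesic that meets $V$ without lying in it arrives with velocity $a-r\theta$ and leaves with velocity $a+r\theta'$. Here $a\in V$, $r>0$, and $\theta,\theta'$ is an arbitrary pair of antipodes.

**(P3)** A flat convex subset of a product projects affinely onto a flat convex subset of each factor. In particular, parallel segments in it have the same speed in each factor.

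**(P4)** A splitting $T=A\times B$ of a cone is determined by the splitting it induces at any point $y$. Indeed, $A$ consists of the asymptotic velocities $\lim c(t)/t$ of the rays $c$ from $y$ that start tangent to $A$.

We quote the following results.

**(Ly)** [Ly, Main Theorem] Suppose a finite-dimensional, geodesically complete CAT(1) space has a non-empty proper closed subset containing all antipodes of its points. Then it is a spherical join or a spherical building.

**(CL)** [CL] Consider a piecewise Euclidean CAT(0) complex of dimension $n\geq2$ with finitely many shapes. Suppose every $(n-1)$-cell lies in at least two $n$-cells, all links of positive dimension are connected, and all one-dimensional links have diameter $\pi$. Then it is a Euclidean building.

**(OR)** [OR, Main Theorem] Suppose the isometry group of a proper, geodesically complete CAT(0) space satisfies the duality condition. Then there is $k$ such that $P(c)$ is a $k$-flat for a dense $G_\delta$ set of complete unit speed geodesics $c$.

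**(Ba)** [Ba2, III.1.1 and III.3] Let $G$ be any group of isometries of a proper, geodesically complete CAT(0) space.

1. If $c(+\infty)$ is dual to $c'(-\infty)$, there are $c_n\to c$, $t_n\to+\infty$ and $g_n\in G$ with $g_nc_n(t_n+\cdot)\to c'$.
2. If $G$ satisfies the duality condition and there is a rank one geodesic, then $G$ contains a rank one isometry. If moreover the boundary has more than two points, then $G$ contains a non-abelian free group.

Call $x$ a **wide point** if $T_x=V\times C(L)$, where $V$ is Euclidean and $L$ contains points $\theta^-,\theta^+$ with $d(\theta^-,\theta^+)>\pi$ and $\theta^+$ not isolated.

Suppose $X$ satisfies (H) and has no wide point. Then all links of positive dimension are connected of diameter $\pi$, so all maximal cells have the same dimension. By (CL),

$$\text{if $X$ has no wide point, it is a tree or a Euclidean building.}\tag{2.1}$$

## 3. Conserved functions on cones

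A *velocity function* $h$ on a polyhedral space is a family of continuous functions $h_C:V_C\to\mathbb R$, one for each cell, compatible with restriction to faces. It is *conserved* if $h(\dot c)$ is constant along every geodesic $c$. A conserved function induces one on each tangent cone.

Let $h$ be conserved on a polyhedral cone $T$. For $u\in T$, let $f(u)$ be its value on the ray $t\mapsto tu$. Every ray eventually stays in one cell. Hence the value of $h$ on any ray is $f$ of its asymptotic velocity.

A factor $A$ of $T=A\times B$ is **round** if $f(a,b)$ depends only on $|a|$ and $b$. By the preceding remark, a round factor induces round factors of all the tangent cones of $T$. We use the same word for a subspace of a Euclidean space carrying a function $f$.

**Lemma 3.1.** *Let $A,A'$ be non-orthogonal round subspaces of a Euclidean space, with $\dim A\ge2$. Then $A+A'$ is round.*

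*Proof.* Since $A'$ is spanned by lines not orthogonal to $A$, we may assume $A'=\mathbb Re$ with $e\notin A$. Reflection in $e^\perp$ preserves $f$ and moves $A$ to a different hyperplane of $A+\mathbb Re$. In dimension at least 3, the orthogonal groups of two distinct hyperplanes generate a group that is transitive on spheres. ∎

**Lemma 3.2.** *Let $h$ be conserved on a polyhedral cone $T$.*

(a) *A factor $C(\Lambda)$, with $\Lambda$ disconnected and $\Lambda\ne S^0$, is round.*

(b) *We have $T=V\times\prod R_\alpha$, where $V$ is Euclidean and no $R_\alpha$ has a line factor. Each $R_\alpha$ is round or is the cone over a thick irreducible building of positive dimension.*

(c) *There is a splitting $T=S\times A_1\times\dots\times A_s$, unique up to the order of the $A_i$, such that:*

- *$S$ is the cone over a spherical building, possibly empty or not thick;*
- *each $A_i$ is round, of dimension at least 2;*
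- *whenever $T_yT$ is Euclidean, its maximal round subspaces of dimension $\ge2$ are those $T_{y_i}A_i$ that have dimension $\geq 2$.*

*Each $R_\alpha$ is a factor of $S$ or of some $A_i$.*

*Proof.* Suppose $T=C(\Lambda)\times B$. Fix $r>0$ and $b\in B$, and put $F(\theta)=f(r\theta,b)$. Points with a common antipode have the same value of $F$, since the corresponding rays extend the same incoming ray.

(a) Two points of one component have a common antipode. So do two points of different components: use a third component, or an antipode of one of them within its own component if that has positive dimension.

(b) Decompose $T$ into irreducible factors and collect the lines in $V$. Let $R_\alpha=C(\Lambda)$ be a remaining factor that is not round. Then $\Lambda$ is connected by (a), and some $F$ as above takes infinitely many values.

Let $F'(\theta)$ be the value of $F$ on the antipodes of $\theta$. Each set $\{F=t\}\cup\{F'=t\}$ is closed and contains all antipodes of its points. At most two of these sets equal $\Lambda$. By (Ly), $\Lambda$ is a building. Since it is not a join, it has a thick irreducible structure.

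(c) Put $n_\alpha=\dim R_\alpha$. Let $W_\alpha$ be $O(n_\alpha)$ if $R_\alpha$ is round, and the Weyl group otherwise. In a thick building, two points of the same type have a common antipode. So $f$ is given, through norms and types, by a $\prod W_\alpha$-invariant function $\bar f$ on
$$\bar V=V\oplus\bigoplus\mathbb R^{n_\alpha}.$$

Let $\bar A_1,\dots,\bar A_s$ be the maximal round subspaces of $\bar V$ of dimension $\ge2$. By Lemma 3.1 they are mutually orthogonal. Each $\mathbb R^{n_\alpha}$ lies in one of them or is orthogonal to all of them. For a building factor this holds because the root lines are round, span $\mathbb R^{n_\alpha}$, and are connected under non-orthogonality. Grouping the factors of $T$ accordingly gives $S$ and the $A_i$, with the first two properties.

Suppose $T_yT$ is Euclidean. Together with its function, it can be identified with a subspace $V\oplus\bigoplus V_\alpha$ of $\bar V$. Here $0\ne V_\alpha\subset\mathbb R^{n_\alpha}$, with equality unless $R_\alpha$ is round. Each $\bar A_i\cap T_yT=T_{y_i}A_i$ is round.

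Conversely, let $A\subset T_yT$ be maximal round of dimension $\ge2$. For round $R_\alpha$, Lemma 3.1 gives $V_\alpha\subset A$ or $V_\alpha\perp A$. By rotating the round coordinates into the subspaces $V_\alpha$, we see that $A+\sum_{V_\alpha\subset A}\mathbb R^{n_\alpha}$ is round in $\bar V$. So $A$ lies in some $\bar A_i$. This proves the third property.

Uniqueness follows from that property at an interior point of a top-dimensional cell, and (P4). ∎

We call the splitting in (c) *canonical*, and put
$$\kappa(T)=\dim S+s.$$
By uniqueness, the canonical splitting of $T_yT$ is the induced one, except that any one-dimensional $T_{y_i}A_i$ is moved into the factor $S$. In particular,
$$\kappa(T_yT)=\kappa(T).\tag{3.1}$$

## 4. Conservation and duality

### 4.1. A local inequality

For a finite complex $\Sigma$, let $m(\Sigma)$ be the number of its isolated points plus twice the number of its other components. Put
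$$\psi(\Sigma)=m(\Sigma)\,(m(\Sigma)-2).$$
Thus $\psi$ vanishes on $\emptyset$, on $S^0$, and on connected complexes of positive dimension.

We consider pairs of continuous functions $f,g$ on a link $L$ such that
$$g(\theta)\le f(\theta')\ \text{ if } d(\theta,\theta')\ge\pi,\qquad\text{with equality if } d(\theta,\theta')=\pi.\tag{4.1}$$
Call the pair *balanced* if equality holds for all antipodes. With $\Sigma_\theta L$ the space of directions, put
$$\Phi=\sum_{\theta\in L}\psi(\Sigma_\theta L)\,\bigl(f(\theta)-g(\theta)\bigr).$$
Only vertices contribute to this sum. If $f=g$, then $\Phi=0$ and the pair is balanced, by (4.1) applied in both orders.

**Lemma 4.1.** *Let $L$ be a finite connected metric graph of girth $\ge2\pi$, with all degrees $\ge2$. If* (4.1) *holds, then $\Phi\le0$. If $\Phi=0$, the pair is balanced.*

*Proof.* Along a unit speed local geodesic $\ell$ we have $g(\ell(t))=f(\ell(t\pm\pi))$. So $f\circ\ell$ is $2\pi$-periodic.

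A circle of length $2\pi$ is trivially balanced. On a longer circle, (4.1) makes $f$ monotone around the circle, hence constant.

Now let $\theta_0$ have degree $\ge3$. Any two local geodesic rays from $\theta_0$ have a common backward extension. Hence $f\circ\ell$ is the same even function $\varphi$ for all $\ell$ with $\ell(0)=\theta_0$. We may assume that $\varphi$ is non-constant, with least period $2\pi/l$. We may also assume $l$ is odd, since otherwise $f=g$.

The same argument shows that $\varphi$ is even about every parameter at which $\ell$ passes a vertex of degree $\geq3$. Such parameters are therefore multiples of $\pi/l$. Let $\mathcal P$, respectively $\mathcal Q$, be the set of points from which $f$ reads $\varphi$, respectively $\varphi(\cdot+\pi/l)$, along every local geodesic. These points subdivide $L$ into a bipartite graph with edges of length $\pi/l$. We have
$$(f,g)=(\varphi(0),\varphi(\pi))\text{ on }\mathcal P,\qquad (f,g)=(\varphi(\pi),\varphi(0))\text{ on }\mathcal Q.$$
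On each edge, both $f$ and $g$ take all the values of $\varphi$.

Give each geodesic $\sigma$ consisting of $l$ edges the weight $w_\sigma=\prod(\deg v-1)^{-1}$, the product being over its interior vertices. It joins some $p_\sigma\in\mathcal P$ to some $q_\sigma\in\mathcal Q$. The weights of the geodesics ending at a vertex add up to its degree. Hence
$$\Phi=(\varphi(0)-\varphi(\pi))\sum_\sigma w_\sigma(\deg p_\sigma-\deg q_\sigma).\tag{4.2}$$

We use the following observation. Suppose any two vertices of $\mathcal P$ are at most $l-1$ edges apart, and let $p\in\mathcal P$ and $q\in\mathcal Q$ be $l$ edges apart. Then every edge at $q$ begins a geodesic to $p$. By the girth bound, these geodesics end in distinct edges. So $\deg q\le\deg p$.

Suppose all vertices are at most $l$ edges apart. The observation then applies to both classes, so $\Phi=0$. Any two edges lie on a closed path of at most $2l$ edges. So the diameter is $\pi$ and the pair is balanced.

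Otherwise there are vertices $q,q'$ that are $l+1$ edges apart. They lie in the same class, and by symmetry we may assume it is $\mathcal Q$. Let $pq'$ be the last edge of a geodesic from $q$ to $q'$. This whole edge is antipodal to $q$. So (4.1) gives
$$\varphi(0)=g(q)=\min\varphi<\max\varphi=f(q)=\varphi(\pi).$$
A similar pair in $\mathcal P$ would give the opposite inequality, so there is none. The observation now gives $\deg q_\sigma\le\deg p_\sigma$ for all $\sigma$. The inequality is strict for the pair $p,q$, because the edge $pq'$ is not used. By (4.2), $\Phi<0$. ∎

The incidence graph of a finite affine plane illustrates the last case. That case cannot be excluded locally.

Let $h$ be a velocity function on a polyhedral cone $C(L)$, and fix $r>0$. Let $f(\theta)$ and $g(\theta)$ be its values for outward and inward motion at speed $r$ on the ray through $\theta$. Suppose $h$ is constant along geodesics that miss the apex. Then
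$$g(\theta)=f(\theta')\quad\text{whenever } d(\theta,\theta')=\pi.\tag{4.3}$$
Indeed, a geodesic from $\theta$ to $\theta'$ spans a flat half-plane, and we can use a line in it parallel to the boundary.

**Lemma 4.2.** *Let $L$ be connected of positive dimension. Let $h$ be non-decreasing along all geodesics of $C(L)$, and constant along those that miss the apex. Then $\Phi\le0$. If $\Phi=0$, the pair $f,g$ is balanced.*

*Proof.* Condition (4.1) holds. Identify $L$ with the unit sphere of $C(L)$, and write $T_\theta=\mathbb R\times C(\Sigma_\theta L)$ for the tangent cone of $C(L)$ at $\theta$. Section 3 applies to these cones. By (3.1), $\kappa=\kappa(T_\theta)$ is independent of $\theta$.

*Case 1: some $T_\theta$ is a product of round factors.* Then reversing a segment issuing from $\theta$ does not change its $h$-value. Let $\ell$ be a local geodesic from $\theta$, and let $0\le t<\pi$. The ray from $\theta$ parallel to the ray through $\ell(t)$ misses the apex, and shows that $f(\ell(t))=g(\ell(t))$. By (4.3) this holds for all $t$. So $f=g$.

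*Case 2: $\kappa\ge3$.* All $\Sigma_\theta L$ are connected, since otherwise Lemma 3.2(a) gives $\kappa\le2$. So $\Phi=0$, and it suffices to prove $\operatorname{diam}L\le\pi$.

Suppose $\ell:[0,\lambda]\to L$ is minimizing, with $\lambda>\pi$. We may choose it so that $\ell(0)$ is interior to a maximal cell and the radial vector there has a non-zero component in each $A_i$. Extend $\ell$ slightly as a local geodesic.

Let $\Pi_t\subset T_{\ell(t)}$ be the plane tangent to the cone over $\ell$. Let $\Pi_t^0,\Pi_t^1,\dots,\Pi_t^s$ be its projections to the canonical factors $S,A_1,\dots,A_s$. These are flats. Taking the parallel set inside $S$, put
$$Q_t=P(\Pi_t^0)\times\Pi_t^1\times\dots\times\Pi_t^s=\Pi_t\times N_t.$$

For $t'$ near $t$, the cone $Q_{t'}$ is the tangent cone of $Q_t$ at $\ell(t')$. There are two points to check.

- If a factor $A_i$ becomes one-dimensional at $\ell(t')$, then near that point it coincides with $\Pi_t^i$. So moving it into $S$ changes nothing.
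- For $0\ne y\in\Pi_t^0$, the parallel set of the line through $y$ in $\Pi_t^0$ is a neighbourhood of $y$ in the building cone $S$, and is isometric to $T_yS$. So forming $P(\Pi_t^0)$ commutes with passing to $T_yS$.

Thus the cones $N_t$ are locally constant in $t$. Since $\dim Q_0\ge\kappa\ge3$, they are non-trivial. Transporting a unit vector of $N_0$ along $\ell$ gives a locally isometric immersion into $L$ of a thin one-sided strip along an equatorial arc of the unit 2-sphere. The arc is mapped to $\ell$. An equatorial arc of length $>\pi$ can be shortened inside such a strip with its ends fixed. This is a contradiction.

*Case 3: $\kappa\le2$, and Case 1 does not apply.* We reduce to Lemma 4.1. Let $L'$ be the closed set of those $\theta$ with $\dim T_\theta\ge3$. At such a point the canonical splitting must be $S\times A$, with $S$ one-dimensional and not round. So $S=\mathbb Re$, by Lemma 3.2(a). Since $h$ is not symmetric under $e\mapsto-e$, the unit vector $e$ can be chosen consistently along $L'$.

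Let $\sigma(\theta)$ be the angle between $e$ and the radial vector. Call $\theta\in L'$ a *pole* if $\sigma(\theta)\in\{0,\pi\}$. Poles are isolated. At any other point of $L'$, the radial vector has a non-zero $A$-component, so $A$ has a line factor. Hence such a point is interior to $L'$, and $\Sigma_\theta L$ is connected.

Call the components of $L'\setminus\{\text{poles}\}$ *blocks*. On the cone over a block, the flow of $e$ is locally a translation. Its flow lines project to geodesics along which $\sigma$ runs through $(0,\pi)$. So a block is the open spherical suspension of its compact connected level set $\sigma=\pi/2$. Its ends are two poles. At each of them it accounts for one positive-dimensional component of the space of directions.

Outside the blocks, $L$ is a graph. Replace each block by two of its meridians that form a closed geodesic. This gives a graph $\bar L\subset L$ with
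$$\deg\theta=m(\Sigma_\theta L).$$
It is isometrically embedded: each chosen circle is, and a shortest path that passes through a pole meets the blocks along meridians. The sum $\Phi$ is the same for $L$ and $\bar L$.

Two points at distance $>\pi$ do not lie in the same block, so $\bar L$ can be chosen to contain them both. Lemma 4.1 now gives both assertions. ∎

### 4.2. The conservation law

Assume (H), and subdivide so that $X$ is simplicial. Let $M\subset\partial X$ be non-empty, closed and Γ-invariant. With $b_\xi$ a Busemann function of $\xi$, put
$$\delta(x,y)=\max_{\xi\in M}\bigl(b_\xi(y)-b_\xi(x)\bigr).$$
This function is Γ-invariant and 1-Lipschitz in each variable.

**Proposition 4.3.** *There is a conserved function $h$ on $X$ such that $\delta(c(s),c(t))=(t-s)\,h(\dot c)$ for every geodesic $c$ and all $s<t$.*

*Proof.* Busemann functions are convex. So the *slope* $\delta(c(s),c(t))/(t-s)$ is non-decreasing in both $s$ and $t$. Let $D^-(t)\le D^+(t)$ be its one-sided limits at $t$.

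We prove the following by downward induction on $j$. It is vacuous for $j=\dim X$, and for $j=0$ it gives the proposition.

> $(I_j)$ On each simplex $C$ of dimension $>j$, we have $\delta(x,y)=h_C(y-x)$ with $h_C$ continuous and positively homogeneous. Moreover $D^-=D^+$ wherever a geodesic meets an open simplex of dimension $\ge j$ without being tangent to it.

Assume $(I_{j+1})$. Let $E$ be an open $j$-simplex, and take $x\in E$, $a\in V_E$, $r>0$ and $\theta\in L_E$. Let $f(\theta)$ be $D^+$ for a segment leaving $x$ with velocity $a+r\theta$. Let $g(\theta)$ be $D^-$ for a segment arriving with velocity $a-r\theta$. By (P2), $g(\theta)\le f(\theta')$ for antipodes.

Let $K$ be a component of $L_E$ of positive dimension. By $(I_{j+1})$, the function $v\mapsto h(a+v)$ on $C(K)$ satisfies the hypotheses of Lemma 4.2. In particular, by (4.3), $f$ and $g$ take the same set of values on $K$.

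We will twice use the following identity for a Γ-invariant quantity attached to pairs $E\subset C$, where $\dim C=j+1$:
$$\sum_{C\bmod\Gamma}\frac1{|\Gamma_C|}\sum_{E\subset C}=\sum_{E\bmod\Gamma}\frac1{|\Gamma_E|}\sum_{C\supset E}.\tag{4.4}$$
For such a pair, $\theta_{E,C}$ is the inward unit normal of $E$ in $C$. It is a vertex of $L_E$, and it is isolated exactly when $C$ is maximal. All integrals in $(a,r)$ are over $|a|^2+r^2\le1$, $r>0$.

*Step 1: the first flux.* We claim that
$$\Phi_1:=\sum_{\theta\in L_E\text{ isolated}}(f(\theta)-g(\theta))\ge0.$$
If there are at least two isolated points, sum $g(\theta)\le f(\theta')$ along a cyclic ordering of them. If there is exactly one, there is also a component $K$ as above, and
$$g(\theta)\le\min_Kf\le\max_Kg\le f(\theta).\tag{4.5}$$

Let $C$ be a maximal $(j+1)$-simplex. On each chord of $C$, the value $D^+$ at the entry is at most the value $D^-$ at the exit. Integrating over all chords with velocity $v$, and then over $|v|\le1$, gives
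$$\sum_{E\subset C}\int_E\int r\,(f-g)(\theta_{E,C})\,da\,dr\,dx\le0.$$
By (4.4) and $\Phi_1\ge0$, equality holds throughout. So $\Phi_1=0$ almost everywhere. Also the slope is constant on almost every chord of $C$, and hence on every chord.

*Step 2: translation invariance.* Let $x,y$ be interior points of this $C$, and let $\xi$ realize $\delta(x,y)$. The slope of the convex function $b_\xi$ on a terminal part of $[x,y]$ is at most that of $\delta$. By Step 1, this equals the mean slope of $b_\xi$. So $b_\xi$ is affine on $[x,y]$.

The function $b_\xi$ is differentiable in the interior of $C$, because it is convex, 1-Lipschitz, and at each point decreases at unit rate in some direction. Its gradients at $x$ and $y$ therefore agree. Hence, for $u\in V_C$ and $t$ of either sign,
$$\delta(x+tu,y+tu)\ge\delta(x,y)+o(t).$$
This holds for all interior $x,y$. So the Lipschitz function $t\mapsto\delta(x+tu,y+tu)$ has derivative zero almost everywhere, and is constant.

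This proves the first part of $(I_j)$. Now $f$ and $g$ are independent of $x$ and continuous in $(a,r)$. So $\Phi_1=0$ everywhere.

*Step 3: disconnected links.* If $L_E$ is discrete, every ordered pair of distinct points is consecutive in some cyclic ordering. So $\Phi_1=0$ shows that $f,g$ is balanced.

Suppose $L_E$ is disconnected and has a component $K$ of positive dimension. For an isolated $\theta$, the equation $\Phi_1=0$ forces equality in (4.5). For another positive-dimensional component $K'$, we have $\max_Kg\le\min_{K'}f$, and also the same with $K$ and $K'$ exchanged. It follows that $f=g$ is constant on $L_E$.

In both cases the pair is balanced and $\Phi=0$.

*Step 4: the second flux.* Every $(j+1)$-simplex $C$ satisfies $\sum_{E\subset C}\operatorname{vol}(E)\,\theta_{E,C}=0$. Taking the inner product with $\int_{|v|\le1}h_C(v)\,v\,dv$ gives
$$\sum_{E\subset C}\operatorname{vol}(E)\int r\,(f-g)(\theta_{E,C})\,da\,dr=0.$$
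Multiply by $\psi(L_C)$ and apply (4.4). The space of directions of $L_E$ at $\theta_{E,C}$ is $L_C$. So we obtain
$$\sum_{E\bmod\Gamma}\frac{\operatorname{vol}(E)}{|\Gamma_E|}\int r\,\Phi_E(a,r)\,da\,dr=0,$$
where $\Phi_E(a,r)$ is the sum $\Phi$ for $L_E$.

Each $\Phi_E$ is continuous, and is non-positive by Step 3 and Lemma 4.2. Hence each vanishes identically, and all pairs $f,g$ are balanced. This proves $(I_j)$. ∎

### 4.3. Proof of Theorem B

Let $c$ be the unit speed ray from $o$ to $\eta$. As $t\to\infty$, the quotient $(b_\xi(o)-b_\xi(c(t)))/t$ decreases to $\cos\angle(\xi,\eta)$, where $\angle$ is the Tits angle. Since $M$ is compact, Proposition 4.3 gives
$$\max_{\xi\in M}\cos\angle(\xi,\eta)=\lim_{t\to\infty}\frac{\delta(c(t),o)}t=\delta(c(1),o).\tag{4.6}$$
The left side is Γ-invariant and equals 1 exactly on $M$. The right side is continuous in $\eta$. So this function is constant on orbit closures. Taking $M=\overline{\Gamma\zeta}$, we see that $\zeta\in\overline{\Gamma\eta}$ implies $\eta\in\overline{\Gamma\zeta}$.

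Now let $c$ be a complete geodesic. Choose $\gamma_n$ with $d(\gamma_no,c(n))$ bounded, and pass to a subsequence with $\gamma_n^{-1}o\to\zeta$. Then $\zeta$ is dual to $c(+\infty)$, and $\gamma_n^{-1}c(-\infty)\to\zeta$. Hence $c(-\infty)\in\overline{\Gamma\zeta}$. The set of points dual to $c(+\infty)$ is closed and invariant, so it contains $c(-\infty)$. ∎

## 5. Splitting

**Proposition 5.1.** *Let $Z$ be a polyhedral space with a wide point $x$. Let $h$ be a conserved function invariant under a cocompact group of isometries. Then $T_x$ is round, or $Z$ is a non-trivial product.*

*Proof.* Since $x$ is wide, $T_x$ is not the cone over a building. So its canonical splitting has a factor $A_1$. Assume $A_1\ne T_x$.

A *mark* at a point $p$ is a splitting $T_p=A\times B$ of one of two kinds. It is *large* if $A$ is a canonical factor $A_i$. It is *small* if $A$ is a one-dimensional factor of $S$.

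By §3, a mark at $p$ induces marks at nearby points, and all large marks near $p$ are induced by the finitely many large marks at $p$. By (P4), the continuation of a mark along a path is unique if it exists. A mark that can be continued along a segment extends to a neighbourhood of that segment.

**Claim.** *Every large mark can be continued along every segment from its base point.*

Suppose not, and let $\rho$ be the infimum of the lengths of the offending segments. By cocompactness and the remarks above, the infimum is attained, say by a large mark at $p$ and a segment $[p,z]$. In particular $\rho>0$. Every large mark extends over the open $\rho$-ball about its base point.

The segment $[p,z]$ is tangent to $A$. Otherwise we could move $p$ slightly in a $B$-direction to a point $p'$ closer to $z$. The mark induced at $p'$ is large, so it would extend over $B_\rho(p')\supset[p,z]$.

At points of $[p,z)$ near $z$, the continued mark is not induced from $z$. It is therefore small, and $A$ is the line tangent to the segment. Let $\nu\in T_z$ be the direction of $p$. We show:

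> (†) If $\angle(u,\nu)<\pi/2$, then the ray from $u$ asymptotic to $\nu$ starts in a line factor of $T_uT_z$.

Scale $u$ down so that it lies in $B_\rho(p)$, and work in the flat sector between $u$ and $\nu$. The perpendicular from $u$ to the ray $\nu$ lies in $B_\rho(p)$. It is tangent to $B$ at its foot, and hence everywhere. So $A$ is still a line at $u$. By (P3), this line is parallel to $\nu$. This proves (†).

Write $T_z=V\times\prod R_\alpha$ as in Lemma 3.2(b). If $\nu\in V$, translation along $\nu$ shows that the mark is induced from $z$. So some component $\nu_\alpha$ is non-zero.

Then $\nu\in R_\alpha$. Otherwise, replacing $\nu_\alpha$ by $0$ gives a vector $u$ that violates (†), because $R_\alpha$ has no line factor.

Moreover $R_\alpha$ is not the cone over a thick irreducible building of positive dimension. If it were, take a vertex $u\ne\nu$ of a chamber containing $\nu$. Such chambers have diameter $<\pi/2$, and the only line factor of $T_uR_\alpha$ is the radial one. This again violates (†).

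So $R_\alpha$ is a one-dimensional factor of $S$, or a factor of some $A_i$. In the first case $R_\alpha$ induces our mark. In the second case $T_\nu A_i$ must be one-dimensional, because our mark is small, and so $A_i$ induces it. Both cases are contradictions, and the claim follows.

The mark $A_1$ at $x$ therefore extends to all of $Z$. The $B$-leaves of the resulting local product structure are complete and locally convex, hence closed and convex. They are geodesically complete.

By cocompactness, there is $\varepsilon>0$ such that every $3\varepsilon$-ball lies in a conical ball. Each conical ball carries the splitting of its centre. So for leaves $W$ and $W'$, the function $d(\cdot,W)$ on $W'$ is locally constant wherever it is less than $\varepsilon$. Hence nearby leaves are parallel, and therefore all leaves are. Thus $Z$ is the parallel set of one leaf $W$, and $Z=Y\times W$. Both factors are non-trivial. ∎

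## 6. Minimal actions

**Proposition 6.1.** *Let $Z$ be a polyhedral space with a wide point. Let $G$ be a cocompact group of isometries acting minimally on $\partial Z$. Then $G$ contains a rank one isometry.*

The set of dual pairs is non-empty, closed and $G\times G$-invariant. So all pairs are dual. By (Ba)(1), (OR) and Baire's theorem, there is a dense $G_\delta$ set of *generic* geodesics $c$ with the following two properties:

- $P(c)$ is a $k$-flat;
- every complete unit speed geodesic is a limit of geodesics $g_nc(t_n+\cdot)$, with $g_n\in G$ and $t_n\to+\infty$.

Taking limits, we see that every geodesic lies in a $k$-flat. If $k=1$, we are done by (Ba)(2). **We assume $k\ge2$ and derive a contradiction.**

Call $\alpha\in\partial Z$ *regular* if it is the forward end of a generic geodesic. Call a $k$-flat $F$ *thin* if $P(F)=F$.

### 6.1. Generic flats

Part (a) of the next lemma is related to the orthogonality argument in [St3, §4.1].

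**Lemma 6.2.** *Let $F$ be a thin $k$-flat.*

(a) *For affine subspaces $W,W'\subset F$, the nearest point projection to $P(W')$ maps $P(W)$ into $P(W)\cap P(W')=P(W+W')$.*

(b) *For a dense set of directions, the lines $\ell\subset F$ in that direction satisfy $P(\ell)=F$.*

*Proof.* (a) On a flat parallel to $W$, the distance to $P(W')$ is convex and bounded, hence constant. So this flat projects to a parallel flat in $P(W')$. In particular, it lies in $P(W')$ if it meets $P(W')$. The product structure of $P(W')$ then gives the equality.

(b) For $y\notin F$, let $U(y)$ be the set of vectors $u$ of $F$ with $y\in P(\mathbb Ru)$. By (a), it is a proper linear subspace. Its dimension is upper semicontinuous in $y$.

If $y'$ is near $y$, then so is its projection $y''$ to $P(U(y))$. By (a), $U(y'')\supset U(y)+U(y')$. Hence $U(y')\subset U(y)$. By separability, countably many proper subspaces contain all the $U(y)$. ∎

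The next lemma is a version of the classical recurrence argument for parallel sets; compare [OR, §3].

**Lemma 6.3.** (a) *A $k$-flat with a regular point at infinity is thin.*

(b) *Let $H$ be a flat $k$-dimensional half-space. Let $\rho\subset H$ be a ray to a regular point, not parallel to the boundary of $H$. Then every $k$-flat $F'\supset\rho$ coincides with $H$ near $\rho(t)$, for all $t>0$.*

*Proof.* Let $c$ be generic with the given forward end, and choose $g_nc(t_n+\cdot)\to c$. Under $g_n$, each flat or half-space in question subconverges to a $k$-flat containing a line parallel to $c$. This limit must be $P(c)$. Distinct parallel flats would have distinct limits, which proves (a).

By (P1), the angle between two flat half-strips along a common geodesic is locally constant. If (b) failed, some normal direction to $\rho$ in $F'$ would make an angle at least $\phi>0$ with all normal directions in $H$, at every $\rho(t)$ with $t>0$. The point at distance 1 in that direction would stay at distance at least $2\sin(\phi/2)$ from all the corresponding points of $H$. The two limits would then differ. ∎

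Call a $k$-flat *generic* if it contains generic geodesics in a dense set of directions.

**Lemma 6.4.** *Every thin $k$-flat is a pointed limit of generic flats.*

*Proof.* Let $\mathcal F$ be the closure of the set of isometric embeddings $\mathbb R^k\to Z$ with thin image. Fix a unit vector $u$. The $\phi\in\mathcal F$ for which $t\mapsto\phi(tu)$ is generic form a $G_\delta$ set.

This set is dense. Indeed, let $\phi$ have thin image $F$. By Lemma 6.2(b), after a small rotation we have $P(\phi(\mathbb Ru))=F$. If generic geodesics $c_n$ converge to this line, then the thin flats $P(c_n)$ converge to $F$.

Now apply Baire's theorem to a countable dense set of vectors $u$. ∎

**Lemma 6.5.** *Let $H$ be a flat $k$-dimensional half-space with boundary $W$, and suppose that regular points are dense in its ideal boundary.*

(a) *Let $x\in W$, and let $B_\varepsilon(x)$ be conical. Let $D$ be the open $\varepsilon$-ball in a $k$-flat of $T_x$ that contains $T_xH$. Then $D\subset P(W)$.*

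(b) *$H$ is contained in a $k$-flat.*

*Proof.* (a) Let $\beta$ be an ideal point of $W$. Choose regular points $\alpha_i\to\beta$ in the open hemisphere at infinity of $H$. Extend the ray $x\alpha_i$ backwards through $D$ to a complete geodesic, and let $F_i$ be a $k$-flat containing it.

The flats $T_xF_i$ and $T_xD$ share a line through the apex. By Lemma 6.3(b), they agree near a point of that line. By convexity they are equal. Hence $D\subset F_i$.

A limit of the $F_i$ is a flat containing both $D$ and the ray $x\beta$. So for $y\in D$, the ray $y\beta$ starts inside $D$, parallel to $x\beta$. The same holds for the ideal point of $W$ opposite to $\beta$. The two rays from $y$ therefore form a line. Since $\beta$ was arbitrary, $y\in P(W)$, as in Lemma 6.2(a).

(b) Choose $x\in W$ such that a neighbourhood of $x$ in $W$ lies in one open cell. Then $T_xW$ lies in a Euclidean factor of $T_x$. Take a ray $\rho$ from $x$ as in Lemma 6.3(b), and a $k$-flat $F'\supset\rho$.

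The flat $T_xF'$ contains $\dot\rho(0)+u$ for all small $u\in T_xW$. It therefore contains $T_xW$, and hence $T_xH$. By (a), the ray in the cross section of $P(W)$ that corresponds to $H$ extends beyond its endpoint.

The enlarged half-space has the same ideal boundary, so the argument applies to it as well. Since the cross section is complete, a maximal extension is a line. ∎

### 6.2. Crossings and their walls

A *crossing* at $x$ is a short geodesic through a wide point $x$, with $T_x=V\times C(L)$, that comes from $\theta^-\in L$ and goes to $\theta^+\in L$, where $d(\theta^-,\theta^+)>\pi$ and $\theta^+$ is not isolated. Crossings are stable: by (P2), every nearby segment also meets $V$, with nearby $\theta^\pm$.

Suppose a $k$-flat $F$ contains a crossing. The line $\theta^-\theta^+$ has no other parallel in $C(L)$, since a parallel would give a path of length $\pi$ in $L$. So $T_xF$ lies in the product of $V$ with this line. Hence $T_xF\cap V$ is tangent to a hyperplane $W\subset F$, which we call the *wall* of the crossing. Its unit normals in $F$ are
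$$n^\pm=(\pm a,\ r\theta^\pm),\qquad a\in V,\quad a\perp W,\quad r>0.$$
Let $F^\pm$ be the corresponding half-spaces. If $k$-flats $F_i$ converge to $F$, then they eventually contain nearby crossings, and the walls and normals converge.

**Lemma 6.6.** *Suppose $F$ is thin. Then there is $\varepsilon>0$ such that $P(W)$ contains the segments of length $\varepsilon$ from $x$ in the following directions:*

- *$(a,r\theta)$, for every $\theta$ with $d(\theta^-,\theta)>\pi$;*
- *$(-a,r\theta')$, for some $\theta'$ with $d(\theta',\theta^+)=\pi$.*

*In particular, at every point of $W$, the normal line branches inside $P(W)$ in both directions.*

*Proof.* If $F$ is generic, apply Lemma 6.5(a) to $F^-$ and to $F^+$. In general, approximate $F$ by generic flats. Their crossing points lie in $V$, so they have conical balls of a uniform radius. Limits of points of $P(W_i)$ lie in $P(W)$. The last assertion follows from the product structure of $P(W)$. ∎

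**Lemma 6.7.** *Let a generic flat $F$ contain crossings at $x$ and $x'$, with walls $W$ and $W'$. Suppose $x'$ is interior to the half-space $F^-$ of $W$. Then $W$ and $W'$ are parallel or perpendicular.*

*Proof.* Suppose not. Use coordinates $F=W\times\mathbb R$, with the origin in $W\cap W'$ and $F^-=\{t\le0\}$. Then
$$W'=\{(y,t):\langle y,e\rangle=\lambda t\},\qquad |e|=1,\quad\lambda\ne0.$$

*A fan of flats.* Write $P(W)=W\times Y$. Take a short geodesic arc $\theta(s)$ in $L$ near $\theta^+$, and put $b(s)=(a,r\theta(s))$. These vectors generate a Euclidean convex cone $\Omega$ inside the product of $\mathbb Ra$ with a plane sector.

By Lemma 6.6 and convexity, a neighbourhood $\Omega_0$ of the apex in $\Omega$ lies in $Y$. So $Q=W\times\Omega_0$ is a flat convex subset of $P(W)$.

By Lemma 6.5(b), $F^-$ extends in the direction $b(s)$ to a $k$-flat $F_s$. This flat is thin, by Lemma 6.3(a). It contains the crossing at $x'$, and the wall $W'_s\subset F_s$ of that crossing has the same equation as $W'$. For small $t>0$, these walls sweep out the curved hypersurface
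$$N=\{(y,t\,b(s)):\langle y,e\rangle=\lambda t\}$$
of the fan $\{(y,t\,b(s))\}\subset Q$.

*A Euclidean direction.* Among the open cells meeting a bounded open piece of $N$, take one of maximal dimension. It contains a neighbourhood in $N$ of some point $p=(y,t\,b(s))$. Write $T_p=V'\times C'$, where $V'$ is tangent to this cell. Then $T_pW'_s\subset V'$.

The cell is convex, so for small $\sigma$ it contains the midpoint of the two points $(y,t\,b(s\pm\sigma))$. In $Q$ this midpoint is $p-tr(1-\cos\sigma)\theta(s)$. Hence the vector $-\theta(s)$ belongs to $T_pQ\cap V'$. Put
$$w=-\theta(s)+r\,b(s)\in T_pQ.$$
This vector is orthogonal to $T_pF_s$.

For small $\tau>0$, the point $p+\tau w$ lies in $P(W)$. By Lemma 6.2(a), its projection to $P(W_s')$ lies in $P(F_s)=F_s$. So this projection is $p$. Therefore
$$\langle w,m\rangle\le0\quad\text{for all }m\in T_pP(W'_s).\tag{6.1}$$

*The contradiction.* Let $m^\pm=(\pm a',\nu^\pm)\in V'\times C'$ be the unit normals of $W'_s$ in $F_s$ at $p$. Apply Lemma 6.6 to $F_s$ and $W'_s$. It shows that $T_pP(W'_s)$ also contains vectors $m_1^\pm=(\pm a',\nu_1^\pm)$ with $\nu_1^\pm\ne\nu^\pm$. All four $C'$-components have the same length $r'>0$.

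Since $-\theta(s)\in V'$, (P3) shows that $w$ and $r\,b(s)$ have the same $C'$-component. Since $\lambda\ne0$, the vector $b(s)\in T_pF_s$ is not tangent to $W'_s$. So this component is a positive multiple of $\nu^-$ or of $\nu^+$. By symmetry, assume $w=(w_0,\omega\nu^-)$ with $\omega>0$. Then
$$0=\langle w,m^+\rangle=\langle w_0,a'\rangle-\omega r'^2.$$
The midpoint $m=(a',\nu)$ of $m^+$ and $m_1^+$ lies in $T_pP(W'_s)$, and $|\nu|<r'$. Hence
$$\langle w,m\rangle\ge\langle w_0,a'\rangle-\omega r'|\nu|>0.$$
This contradicts (6.1). ∎

### 6.3. Proof of Proposition 6.1

Since $Z$ has a wide point and crossings are stable, some generic geodesic contains a crossing. Its parallel set $F_0$ is a thin flat. Let $n^+$ be the positive normal of the wall.

Every line of $F_0$ through the crossing point that makes an acute angle with $n^+$ also gives a crossing. By Lemma 6.2(b), and since $k\ge2$, we can choose $k+1$ such lines $\ell_0,\dots,\ell_k$ with $P(\ell_i)=F_0$ that make pairwise distinct angles with $n^+$.

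Let $F$ be a generic flat, and let $c\subset F$ be a generic geodesic. For each $i$, choose $g_nc(t_n+\cdot)\to\ell_i$. Then $g_nF\to F_0$. By stability, $c$ contains $k+1$ crossings, at distinct times, whose positive normals in $F$ make pairwise distinct acute angles with $c$. So no two of their walls are parallel.

Each of these crossing points lies on the negative side of the later walls. By Lemma 6.7, the $k+1$ walls are pairwise perpendicular. This is impossible in $\mathbb R^k$. ∎

## 7. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** If $X$ is a tree, apply Theorem B and (Ba)(2). By (2.1), we may therefore assume that $X$ has a wide point $x$ and is not a product.

Let $M\subset\partial X$ be non-empty, closed and invariant. Proposition 4.3 gives an invariant conserved function. By Proposition 5.1, $T_x$ is round for it. So, with $o=x$, the function (4.6) is independent of $\eta$. This means that $M=\partial X$.

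Thus Γ acts minimally on $\partial X$, and Proposition 6.1 gives a rank one isometry. ∎

**Proof of Corollary C.** By the de Rham theorem of Foertsch and Lytchak [FL], a finite-dimensional geodesic space splits uniquely into a Euclidean factor and irreducible non-Euclidean factors. Write $X=\mathbb R^m\times X_1\times\dots\times X_q$. If $q=0$, then Γ is virtually abelian by Bieberbach's theorem.

Otherwise, pass to a finite index subgroup that preserves the factors. It acts cocompactly on each $X_i$, and by Theorem B it satisfies the duality condition there. It suffices to find a non-abelian free group in one of its images.

Suppose first that $X$ has a wide point. A cone $C(L)$ with $\operatorname{diam}L>\pi$ is irreducible. So, by uniqueness of the decomposition of the tangent cone, some $X_i$ has a wide point. For a closed invariant $M\subset\partial X_i$, the function $\delta$ depends only on the $X_i$-coordinates. The proof of Theorem A therefore applies to $X_i$, since §§5–6 do not use discreteness. Now (Ba)(2) gives a free subgroup.

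If $X$ has no wide point, then $X_1$ is a tree or a Euclidean building, and its boundary is a thick spherical building. Let $M$ be the compact invariant set of barycentres of its chambers. Antipodes of points of $M$ lie in $M$, and antipodality is an open relation on $M$. Any two points of $M$ have a common antipode. Antipodes are joined by geodesics, so they are dual.

We use π-convergence [PS, Lemma 19], whose proof does not use discreteness. It says that if $g_no\to\xi$ and $g_n^{-1}o\to\eta$, then $g_n\to\xi$ uniformly on compact sets of antipodes of $\eta$. Applying it with $\eta$ a common antipode of two points shows that the action on $M$ is minimal. Hence all pairs in $M$ are dual.

The set $M$ contains three pairwise antipodal points. Given $l\geq3$ such points $\xi_1,\dots,\xi_l$, choose $g_n$ with $g_n^{\pm1}o\to\xi_l$. For large $n$, the $2l-2$ points $\xi_i$ and $g_n\xi_i$, $i<l$, are pairwise antipodal. So there are five points with pairwise antipodal compact neighbourhoods $U_0,\dots,U_4$ in $M$.

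By π-convergence, there is an element $g$ with $gU_i\subset U_1$ for $i\ne2$, and $g^{-1}U_i\subset U_2$ for $i\ne1$. There is a similar element $g'$ for $U_3$ and $U_4$. Every non-trivial reduced word in $g$ and $g'$ moves $U_0$ off itself. So they generate a free group. ∎
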